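\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cH}{{\cal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Quantum Scrambling with Few-Body Interactions: \\ a Proof of the Chaos Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the chaos bound of Maldacena, Shenker and Stanford, and the fast scrambling bound of Sekino and Susskind, for correlators averaged over pairs of sites. The result holds for every $k$-local Hamiltonian of $N$ spins or fermions with norm of order $N$, at every inverse temperature $0<\beta<\infty$. The out-of-time-order correlator stays within ${\rm const}\cdot N^{-1}e^{2\pi |t|/\beta}$ of a static time-ordered correlator, and the scrambling time is at least $(\beta/2\pi)\log N-{\rm const}$. No factorization, clustering or thermalization is assumed. The proof controls correlations in the Gibbs state by the initial growth of commutators between different sites. It covers the Sachdev-Ye-Kitaev model and extends to Schr\"odinger operators with general confining potentials.
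\end{abstract}

\section{Introduction}

We study $N$ quantum spins or fermions in thermal equilibrium. The state space $\cH$ is finite dimensional, and the $a$-th degree of freedom is probed by a self-adjoint operator $V_a$ with $\|V_a\|\le 1$. Any two of these operators commute or anticommute,
\begin{equation}\label{eq:signs}
V_aV_b=\sigma_{ab}V_bV_a,\qquad \sigma_{ab}=\sigma_{ba}\in\{1,-1\},\qquad \sigma_{aa}=1 .
\end{equation}
The basic examples are observables of $N$ different spins, and $N$ Majorana operators. The Hamiltonian is self-adjoint and $k$-local, which means that
\begin{equation}\label{eq:ham}
H=\sum_{I\subset\{1,\dots,N\},\ |I|\le k}H_I,\qquad [H_I,V_a]=0\quad\text{for } a\notin I .
\end{equation}
We set $J=\|H\|/N$. The energy is extensive when $J$ stays bounded as $N\to\infty$. We impose no geometry and no bound on the individual terms $H_I$.

\medskip

For $\beta>0$ let $\rho=e^{-\beta H}/\tr e^{-\beta H}$ and $y=\rho^{1/4}$. We write $A(t)=e^{iHt}Ae^{-iHt}$ and
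\[ [V_b(t),V_a]_\sigma=V_b(t)V_a-\sigma_{ab}V_aV_b(t) . \]
This operator vanishes at $t=0$. The system is said to be scrambled once it has become of order one for a typical pair $a,b$. The averaged squared commutator and its regularized version are
\begin{equation}\label{eq:DC}
D(t)=\frac1{N^2}\sum_{a,b}\tr \rho\,\big|[V_b(t),V_a]_\sigma\big|^2,\qquad
C(t)=\frac1{N^2}\sum_{a,b}\big\|y\,[V_b(t),V_a]_\sigma\, y\big\|_2^2 ,
\end{equation}
and the scrambling time at threshold $\delta>0$ is $t_*(\delta)=\inf\{t\ge0: D(t)>\delta\}$. The out-of-time-order correlator and the time-ordered correlator are
\begin{equation}\label{eq:FT}
\begin{split}
F(t)&=\frac1{N^2}\sum_{a,b}\sigma_{ab}\tr\; yV_a\,yV_b(t)\,yV_a\,yV_b(t),\\
T(t)&=\frac1{N^2}\sum_{a,b}\tr\; y^2V_b(t)V_a\,y^2V_aV_b(t).
\end{split}
\end{equation}
We put $F_d=T(0)$. In a chaotic system one expects $F_d-F(t)\simeq N^{-1}e^{\lambda_Lt}$ until this difference is of order one. The rate $\lambda_L$ is called the Lyapunov exponent.

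Two conjectures assert that the temperature alone limits this growth. Following work of Hayden and Preskill \cite{HP}, Sekino and Susskind \cite{SS} conjectured that the scrambling time is at least of order $\beta\log N$. Maldacena, Shenker and Stanford \cite{MSS} gave the sharper formulation
\begin{equation}\label{eq:conj}
\lambda_L\le \frac{2\pi}{\beta},\qquad t_*\gtrsim\frac{\beta}{2\pi}\log N .
\end{equation}
According to non-rigorous computations, these bounds are saturated by black holes \cite{ShS} and by the Sachdev-Ye-Kitaev (SYK) model in the limit of low temperature \cite{MS}.

\medskip

The argument for (\ref{eq:conj}) in \cite{MSS} uses the analyticity of $F$ in a strip of width $\beta/2$. It has two physical inputs. The time-ordered correlator must factorize into two-point functions, up to a small error, at all times after a dissipation time. The out-of-time-order correlator must factorize as well at the dissipation time. Later derivations and refinements rest on similar factorization properties, on an assumed exponential form of the correlator, or on the eigenstate thermalization hypothesis; see \cite{TSU2,MuS,PFK,Ku}. Such hypotheses are very hard to check for an interacting Hamiltonian at low temperature. A rigorous proof of (\ref{eq:conj}) is stated as an open problem, for example, in \cite{LO}.

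\medskip

The rigorous results on the growth of commutators come from Lieb-Robinson bounds \cite{LR}. A lower bound of order $\log N$ on the scrambling time was proved in \cite{LSHOH,BGL} for Hamiltonians in which the norms of the terms acting on any one site have a bounded sum. At infinite temperature, bounds of this kind were obtained for the SYK model in \cite{Lu}, for other random Hamiltonians in \cite{Ch}, and for a fermionic matrix model in \cite{LO}; see the review \cite{CLY}. The growth rate in these results is proportional to the coupling strength, and it does not decrease when the system is cooled. A universal bound that does involve $\beta$ was proved by Vikram, Shou and Galitski \cite{VSG}. It concerns a different notion of scrambling, the sustained generation of entanglement, and does not estimate (\ref{eq:DC}) or (\ref{eq:FT}).

\medskip

Here we prove (\ref{eq:conj}) for all Hamiltonians of the form (\ref{eq:ham}) with extensive energy. We need no information on the Gibbs state, so critical points, coexisting phases and glassy phases are included.

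\begin{theorem}\label{thm:main}
Assume (\ref{eq:signs}) and (\ref{eq:ham}). Let $0<\beta<\infty$ and put
\[ \eps=\frac{2k^2\beta J}{\pi N}. \]
\begin{itemize}
\item[(i)] For all $t\in\bR$,
\[ |F'(t)|\le\frac{2\pi}{\beta}\,\big(F_d-F(t)\big),\qquad 0\le F_d-F(t)\le\eps\, e^{2\pi|t|/\beta}. \]
\item[(ii)] The regularized commutator satisfies
\[ \frac1\beta\int_\bR\rd t\;\frac{C(t)}{\cosh(2\pi t/\beta)}\le\eps . \]
\item[(iii)] For all $\delta,M>0$ there is a constant $s_0$, depending only on $\delta$ and $M$, such that $k^2\beta J\le M$ implies
\[ t_*(\delta)\ge\frac{\beta}{2\pi}\log N-\beta s_0 . \]
\end{itemize}
\end{theorem}

The number $F_d$ is never smaller than the factorized value $(N^{-1}\sum_a\tr y^2V_ay^2V_a)^2$ that appears in \cite{MSS}. If $V_a^2=1$ for all $a$, then $F_d\ge e^{-2k^2\beta J}$, so (i) forces $F$ to remain of order one up to the time $(\beta/2\pi)\log N-{\rm const}$. Both facts are shown at the end of Section \ref{sec:proof}.

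The theorem covers dense random models. Suppose that $H=\sum_j g_jA_j$ with independent standard Gaussians $g_j$ and self-adjoint $A_j$. Then $\|H\|\ge u$ has probability at most $2\dim\cH\cdot e^{-u^2/2v}$, where $v=\|\sum_jA_j^2\|$; see \cite{Tr}. For the SYK model of fixed even degree and for quantum spin glasses in the usual normalization, both $v$ and $\log\dim\cH$ are of order $N$. Hence $J$ is bounded in expectation, and also outside an event of exponentially small probability.

Some averaging over $a,b$ is unavoidable, since neighbouring spins of a chain cease to commute after a time of order one. The summands of $C$ and $D$ are non-negative, so (ii) and (iii) also control most individual pairs. The theorem says nothing at $\beta=0$, and we do not prove that the constant $2\pi$ is attained.

\medskip

Our argument resembles an idea of Erd\H os and Schlein \cite{ES}. For mean field dynamics they showed that observables of different particles have commutators of order $1/N$, and they deduced the approximate factorization of correlations from this estimate. We also use commutators, to obtain the control on correlations that is assumed in \cite{MSS}. In \cite{ES} the passage from commutators to correlations relies on a product initial state. For a Gibbs state we use a sum rule, which needs the commutators only to first order in time.

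The regularization by $y$, the analytic continuation and the differential inequality in (i) go back to \cite{MSS}. Representations of $F$ by its boundary values were used in \cite{Ku}, and sum rules with a positive integrand in \cite{HKT}. In frequency space our sum rule is the first moment of the fluctuation-dissipation relation of \cite{TSU1}. The use of double commutators in Gibbs states is classical \cite{DLS}, and the operator $G$ below is essentially the size operator of \cite{QS}. What is new, to our knowledge, is that after averaging over sites both terms of the sum rule are non-negative, while their sum is of order $1/N$ for every extensive $k$-local Hamiltonian.

\medskip

Section \ref{sec:growth} contains the commutator estimate (Theorem \ref{thm:comm}) and the sum rule (Proposition \ref{prop:sum}). Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. In Section \ref{sec:unbounded} we extend it to Schr\"odinger operators. We also show there that any commutator bound of the type proved in \cite{ES}, whatever its growth rate, implies a chaos bound with rate $2\pi/\beta$.

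\medskip

{\it Notation.} The operator norm is $\|A\|$, the Hilbert-Schmidt norm is $\|A\|_2$, and $\langle A,B\rangle=\tr A^*B$. We put $\|A\|_\rho=\|Ay^2\|_2$, so that $\|A\|_\rho^2=\tr\rho|A|^2$. Matrix elements $A_{mn}$ refer to an eigenbasis of $H$. The eigenvalues of $H$ and $\rho$ are $E_n$ and $p_n$, and $\omega_{mn}=E_m-E_n$. Throughout, $\lambda=2\pi/\beta$. We use two classical inequalities \cite{Bo}: if $u$ is entire of exponential type at most $\Omega$ and $|u|\le1$ on $\bR$, then
\begin{equation}\label{eq:bern}
|u'(t)|\le\Omega\quad(t\in\bR),\qquad |u(z)|\le e^{\Omega|\im z|}\quad(z\in\bC).
\end{equation}

\section{Growth of Correlations}\label{sec:growth}

On the Hilbert space of Hilbert-Schmidt operators we define the self-adjoint maps
\[ G(X)=\sum_aV_aXV_a,\qquad \bH(X)=HX . \]
The initial growth of the commutators between different sites enters through the double commutator of $G$ with $\bH$. It is a sum of $N^2$ terms, one for each pair of sites. The next theorem shows that its norm is only of order $N$.

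\begin{theorem}\label{thm:comm}
Assume (\ref{eq:signs}) and (\ref{eq:ham}). Then
\begin{equation}\label{eq:comm}
\big\|[G,[\bH,G]]\big\|\le4k^2JN,\qquad \Big\|\sum_a[V_a,[H,V_a]]\Big\|\le4k^2JN .
\end{equation}
\end{theorem}

\begin{proof}
Let $B_1,\dots,B_N$ be commuting self-adjoint contractions on a finite dimensional space, and let $B=\sum_aB_a$. Suppose that $A=\sum_{|I|\le k}A_I$, where $A_I$ commutes with $B_a$ for $a\notin I$. With $B_I=\sum_{a\in I}B_a$ we have
\[ e^{i\theta B}Ae^{-i\theta B}=\sum_Ie^{i\theta B_I}A_Ie^{-i\theta B_I}. \]
Consider a matrix element of this operator between two unit vectors, as a function of $\theta$. The right hand side shows that it has exponential type at most $2k$, because $\|B_I\|\le k$. The left hand side shows that it is bounded by $\|A\|$ for real $\theta$. Applying the first inequality in (\ref{eq:bern}) twice, we find
\begin{equation}\label{eq:abstract}
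\big\|[B,[A,B]]\big\|\le4k^2\|A\| .
\end{equation}

The maps $B_a(X)=V_aXV_a$ are self-adjoint contractions. They commute, since the sign in (\ref{eq:signs}) occurs once on each side of $X$. For $a\notin I$, the map $B_a$ commutes with left multiplication by $H_I$. As $\|\bH\|=\|H\|=JN$, the first claim follows from (\ref{eq:abstract}) with $A=\bH$.

For the second claim let $\Gamma_a$ be the operator on $(\bC^2)^{\otimes N}$ given by the first Pauli matrix on the factor $a$, the third Pauli matrix on each factor $b<a$ with $\sigma_{ab}=-1$, and the identity elsewhere. Then $\Gamma_a=\Gamma_a^*$, $\Gamma_a^2=1$ and $\Gamma_a\Gamma_b=\sigma_{ab}\Gamma_b\Gamma_a$. For any signs $\zeta_a=\pm1$, the operators $B_a=\zeta_aV_a\otimes\Gamma_a$ commute, so (\ref{eq:abstract}) applies with $A=H\otimes1$. The average of $[B,[A,B]]$ over all choices of signs equals $\sum_a[V_a,[H,V_a]]\otimes1$.
\end{proof}

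We next relate $F$, $T$ and $C$. Let $S=\{z\in\bC:|\im z|\le\beta/4\}$. We call a function $g$ {\it admissible} if it is bounded and continuous on $S$, analytic in the interior, and satisfies $g(\bar z)=\overline{g(z)}$. The following lemma is stated in the generality needed in Section \ref{sec:unbounded}.

\begin{lemma}\label{lem:strip}
Let $H$ be self-adjoint, with $e^{-sH}$ of trace class for all $s>0$. Let $V_1,\dots,V_N$ be any self-adjoint contractions and $\sigma_{ab}=\sigma_{ba}$ any signs. Then $F$ extends to an admissible function, and
\begin{align}
\re F(t+i\beta/4)&=T(t)-\tfrac12C(t),\label{eq:re}\\
|\im F(t+i\beta/4)|&\le\frac1{N^2}\sum_{a,b}\big\|[V_b(t),V_a]_\sigma\big\| .\label{eq:im}
\end{align}
The function $C$ is even and $0\le C\le4$. There is a finite positive measure $\mu$ on $\bR$ with
\begin{equation}\label{eq:mu}
T(t)=\int\rd\mu(\omega)\,\cos\omega t .
\end{equation}
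\end{lemma}

\begin{proof}
With $Z=\tr e^{-\beta H}$, the extension is
\begin{equation}\label{eq:ext}
F(z)=\frac1{ZN^2}\sum_{a,b}\sigma_{ab}\tr\Big(V_a\,e^{-(\beta/4-iz)H}\,V_b\,e^{-(\beta/4+iz)H}\Big)^2 .
\end{equation}
It is analytic in the interior of $S$, and $|F|\le1$ by H\"older's inequality for Schatten norms. Near either edge of $S$, two of the four exponentials are continuous in Hilbert-Schmidt norm and the other two are bounded and strongly continuous. Hence $F$ is continuous on $S$. Taking adjoints under the trace gives $F(\bar z)=\overline{F(z)}$.

Fix $a,b$ and put $X=yV_b(t)V_ay$. The contributions of this pair to $N^2F(t+i\beta/4)$, $N^2T(t)$ and $N^2C(t)$ are, in this order,
\[ \sigma_{ab}\tr X^2,\qquad\|X\|_2^2,\qquad\|X-\sigma_{ab}X^*\|_2^2 . \]
Expanding the last square gives (\ref{eq:re}). For (\ref{eq:im}) we write
\[ \sigma_{ab}\tr X^2=\|X\|_2^2+\sigma_{ab}\tr X(X-\sigma_{ab}X^*) \]
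and use $\|yAy\|_2\le\|A\|$. The same inequality gives $C\le4$. Replacing $t$ by $-t$ exchanges the roles of $a$ and $b$ in $C$, so $C$ is even.

Finally, consider the self-adjoint operator
\begin{equation}\label{eq:xi}
\xi=\frac1N\sum_aV_ay^2V_a .
\end{equation}
Since $y$ commutes with $H$, we have $T(t)=\tr\xi(t)\xi=\sum_{m,n}|\xi_{mn}|^2\cos\omega_{mn}t$. This is (\ref{eq:mu}).
\end{proof}

Let $g$ be admissible and $u(s)=\re g(s+i\beta/4)$. The real part of $g$ has the boundary values $u$ on both edges of $S$. Poisson's formula for the strip \cite{Wi} therefore reads, for $|\tau|<\beta/4$,
\begin{equation}\label{eq:poisson}
\re g(t+i\tau)=\int\rd s\;P_\tau(t-s)\,u(s),\qquad P_\tau(s)=\frac\lambda\pi\,\frac{\cos\lambda\tau\,\cosh\lambda s}{\sinh^2\lambda s+\cos^2\lambda\tau},
\end{equation}
and $\int P_\tau=1$. Choose $t=0$ and $\tau=\beta/4-\eta$, so that $\cos\lambda\tau=\sin\lambda\eta$. As $\eta\downarrow0$, the kernel $\lambda P_\tau/\sin\lambda\eta$ increases to
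\[ K(s)=\frac{\lambda^2}{\pi}\,\frac{\cosh\lambda s}{\sinh^2\lambda s}. \]
It follows that
\begin{equation}\label{eq:normal}
\int\rd s\;K(s)\,\big(u(0)-u(s)\big)=\lim_{\eta\downarrow0}\frac{u(0)-\re g(i\beta/4-i\eta)}{\eta}.
\end{equation}
This holds by monotone convergence if $u\le u(0)$, and by dominated convergence if $u(0)-u(s)=O(s^2)$. The choice $g(z)=\cos\omega z$ gives
\begin{equation}\label{eq:cos}
\int\rd s\;K(s)\,(1-\cos\omega s)=\omega\tanh(\beta\omega/4).
\end{equation}
We will also use the elementary bound
\begin{equation}\label{eq:elem}
1-\cos\omega t\le3\big(|t|+t^2/\beta\big)\,\omega\tanh(\beta\omega/4).
\end{equation}
It follows from $1-\cos x\le\min(x^2/2,x)$ and $\tanh x\ge\frac34\min(x,1)$ for $x\ge0$.

\medskip

We can now convert the commutator estimate into an estimate on correlations.

\begin{proposition}\label{prop:sum}
Assume (\ref{eq:signs}), with $\cH$ finite dimensional, and define
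\[ R=\frac1{N^2}\,\big\langle y^2,[G,[\bH,G]]\,y^2\big\rangle . \]
Then $F_d-T(s)\ge0$ for all $s$, and
\begin{equation}\label{eq:sum}
\int\rd s\;K(s)\,\big(F_d-T(s)\big)+\frac12\int\rd s\;K(s)\,C(s)=R .
\end{equation}
In particular, for all $t\in\bR$,
\begin{equation}\label{eq:toc}
0\le F_d-T(t)\le3R\,\big(|t|+t^2/\beta\big).
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{eq:mu}) we have $T(s)\le T(0)=F_d$, and by (\ref{eq:signs}) we have $C(0)=0$. Thus $u=T-C/2$ satisfies $u\le u(0)=F_d$. We may apply (\ref{eq:normal}) with $g=F$, and it remains to show that the limit equals $R$.

Put $y_\eta=e^{\eta H/2}y$. By (\ref{eq:ext}),
\begin{equation}\label{eq:Xeta}
F(i\beta/4-i\eta)=\frac1{N^2}\sum_{a,b}\sigma_{ab}\tr X_{ab}(\eta)^2,\qquad X_{ab}(\eta)=y_\eta V_b\,e^{-\eta H}\,V_ay_\eta .
\end{equation}
We have $\sigma_{ab}X_{ab}(0)=yV_aV_by$ and
\[ X_{ab}'(0)=y\Big(\tfrac12HV_bV_a+\tfrac12V_bV_aH-V_bHV_a\Big)y . \]
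Therefore
\begin{equation}\label{eq:R}
-\frac{\rd}{\rd\eta}F(i\beta/4-i\eta)\Big|_{\eta=0}=\frac1{N^2}\sum_{a,b}\tr\;y^2V_aV_b\,y^2\big(2V_bHV_a-HV_bV_a-V_bV_aH\big).
\end{equation}
By cyclicity of the trace, the three sums are $2\langle y^2,G\bH Gy^2\rangle$, $-\langle y^2,\bH G^2y^2\rangle$ and $-\langle y^2,G^2\bH y^2\rangle$. They add up to the real number $N^2R$, which proves (\ref{eq:sum}).

Dropping the second term of (\ref{eq:sum}) and using (\ref{eq:mu}) and (\ref{eq:cos}), we obtain
\[ \int\rd\mu(\omega)\,\omega\tanh(\beta\omega/4)\le R . \]
Together with (\ref{eq:elem}) this gives (\ref{eq:toc}).
\end{proof}

By the Cauchy-Riemann equations, $R$ is minus the derivative of $\im F(t+i\beta/4)$ at $t=0$. In view of (\ref{eq:im}), it is at most the initial slope of the averaged norm of the commutators. For mean field interactions this slope is of order $1/N$ for each pair of different particles \cite{ES}. For a dense spin glass it is of order $N^{-1/2}$, and it is essential that Theorem \ref{thm:comm} keeps the sum over pairs inside the norm. Inequality (\ref{eq:toc}) then shows that the time-ordered correlator is nearly constant for $|t|\ll\sqrt N$. This takes the place of the factorization hypothesis of \cite{MSS}.

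\section{Derivation of the Chaos Bound}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\kappa=4k^2J$, so that $\eps=\kappa/(\lambda N)$. By Theorem \ref{thm:comm},
\begin{equation}\label{eq:input}
R\le\frac\kappa N,\qquad\frac1N\sum_a\tr\rho\,[V_a,[H,V_a]]\le\kappa .
\end{equation}
The locality of $H$ will be used only through these two inequalities.

The kernel $P=P_0$ in (\ref{eq:poisson}) is $P(s)=\lambda/(\pi\cosh\lambda s)$. It satisfies
\begin{equation}\label{eq:P}
|P'(s)|\le\lambda P(s),\qquad P(t-s)\le e^{\lambda|t|}P(s),\qquad P(s)\le K(s)/\lambda .
\end{equation}
The function $w=F_d-T+C/2$ is non-negative, and $\int Kw=R$ by Proposition \ref{prop:sum}. Since $F$ is real on the real axis, (\ref{eq:re}) and (\ref{eq:poisson}) give
\[ F_d-F(t)=\int\rd s\;P(t-s)\,w(s)\ge0 . \]
The first property in (\ref{eq:P}) implies $|F'|\le\lambda(F_d-F)$. The other two imply
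\[ F_d-F(t)\le e^{\lambda|t|}\,\frac R\lambda\le\eps\,e^{\lambda|t|}. \]
This proves (i). The left hand side of (ii) equals $\frac12\int PC$, which is at most $\int Pw\le\eps$.

\medskip

To prove (iii) we have to remove the regularization and pass from a time average to a fixed time. We do both by cutting off large frequencies. Replacing $H$ by $\beta H$, we may assume that $\beta=1$ and $\kappa\le4M$.

Define the positive measure
\begin{equation}\label{eq:nu}
\nu=\frac1N\sum_a\sum_{m,n}p_n\,|(V_a)_{mn}|^2\,\delta_{\omega_{mn}} .
\end{equation}
The second inequality in (\ref{eq:input}) says that $\int\omega\,\rd\nu\le\kappa/2$. Symmetrizing in $m,n$ and using $p_n-p_m=(p_n+p_m)\tanh(\omega_{mn}/2)$, we can write it as
\[ \int\rd\nu(\omega)\,\omega\tanh(\omega/2)\le\kappa/2 . \]
For $\Omega\ge2$ we introduce the Fej\'er means
\[ A^\Omega=\int\rd s\;f_\Omega(s)A(s),\qquad f_\Omega(s)=\frac{1-\cos\Omega s}{\pi\Omega s^2}. \]
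Here $f_\Omega$ is a probability density, and $A^\Omega_{mn}=(1-|\omega_{mn}|/\Omega)_+\,A_{mn}$. Distinguishing the cases $|\omega|\le2$ and $|\omega|>2$, one checks that $\min(1,\omega^2/\Omega^2)\le(2/\Omega)\,\omega\tanh(\omega/2)$. Hence
\begin{equation}\label{eq:approx}
\frac1N\sum_a\|V_a-V_a^\Omega\|_\rho^2=\int\rd\nu(\omega)\,\min(1,\omega^2/\Omega^2)\le\frac\kappa\Omega .
\end{equation}
If $\|A\|\le1$, then $z\mapsto A^\Omega(z)$ has exponential type at most $\Omega$, and its norm is at most one on the real axis. By (\ref{eq:bern}), $\|A^\Omega(-i/2)\|\le e^{\Omega/2}$. Since $A^\Omega y^2=y^2A^\Omega(-i/2)$, every bounded $X$ satisfies
\begin{equation}\label{eq:right}
\|XA^\Omega\|_\rho\le e^{\Omega/2}\,\|X\|_\rho .
\end{equation}

Fix $\Theta\ge2$ and set $\Omega=\Theta e^\Theta$. For contractions $A,B$ we write
\[ AB-A^\Omega B^\Omega=A(B-B^\Theta)+(A-A^\Omega)B^\Theta+A^\Omega(B^\Theta-B^\Omega). \]
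Using (\ref{eq:right}) in the second term, we get
\[ \|AB-A^\Omega B^\Omega\|_\rho\le2\|B-B^\Theta\|_\rho+\|B-B^\Omega\|_\rho+e^{\Theta/2}\|A-A^\Omega\|_\rho . \]
We apply this with $(A,B)=(V_b(t),V_a)$ and with $(A,B)=(V_a,V_b(t))$. The norm $\|\cdot\|_\rho$ is invariant under the time evolution. By (\ref{eq:approx}), the quadratic mean of the right hand side over $a,b$ is thus at most $4\sqrt{\kappa/\Theta}$ in each case. With $Y_{ab}=V_b^\Omega(t)V_a^\Omega-\sigma_{ab}V_a^\Omega V_b^\Omega(t)$ we conclude that
\begin{equation}\label{eq:D1}
D(t)^{1/2}\le8\sqrt{\kappa/\Theta}+\Big(\frac1{N^2}\sum_{a,b}\|Y_{ab}\|_\rho^2\Big)^{1/2}.
\end{equation}

The matrix elements of $Y_{ab}$ vanish unless $|\omega_{mn}|\le2\Omega$, and in that case $p_n\le e^\Omega\sqrt{p_mp_n}$. Therefore $\|Y_{ab}\|_\rho^2\le e^\Omega\|yY_{ab}y\|_2^2$. Moreover, $Y_{ab}$ is the average of $V_b(t+s)V_a(s')-\sigma_{ab}V_a(s')V_b(t+s)$ with respect to $f_\Omega(s)f_\Omega(s')\,\rd s\,\rd s'$. By convexity,
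\[ \frac1{N^2}\sum_{a,b}\|Y_{ab}\|_\rho^2\le e^\Omega\int\rd s\;q(s)\,C(t+s),\qquad q=f_\Omega*f_\Omega . \]
We have $q\le\Omega/2\pi$ and, for every $L>0$,
\[ \int_{|s|>L}q\le2\int_{|s|>L/2}f_\Omega\le\frac{16}{\pi\Omega L}. \]
We use $C\le4$ in the region $|s|>L$ and part (ii) in the region $|s|\le L$. Since $\eps\le\kappa/N$, inequality (\ref{eq:D1}) becomes
\[ D(t)^{1/2}\le8\sqrt{\kappa/\Theta}+e^{\Omega/2}\Big(\frac{11}{L}+\kappa\,\Omega\,e^{2\pi L}\,\frac{e^{2\pi|t|}}{N}\Big)^{1/2}. \]
Given $\delta$ and $M$, we first choose $\Theta$ so that the first term is at most $\sqrt\delta/2$. This fixes $\Omega$. We then choose $L$ so that $11e^\Omega/L\le\delta/8$, and finally $s_0$ so that $4M\Omega\, e^{\Omega+2\pi(L-s_0)}\le\delta/8$. With these choices $D(t)\le\delta$ whenever $|t|\le(2\pi)^{-1}\log N-s_0$, which proves (iii).
\end{proof}

It remains to verify the two lower bounds on $F_d$ stated after the theorem. With $\xi$ from (\ref{eq:xi}), and since $\|y^2\|_2=1$,
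\[ F_d^{1/2}=\|\xi\|_2\ge\langle y^2,\xi\rangle=\frac1N\sum_a\tr y^2V_ay^2V_a=\int\rd\nu(\omega)\,e^{-\beta\omega/2}. \]
If $V_a^2=1$ for all $a$, then (\ref{eq:nu}) is a probability measure with mean at most $2k^2J$. By Jensen's inequality the last integral is then at least $e^{-k^2\beta J}$.

\section{Unbounded Hamiltonians}\label{sec:unbounded}

In this section $\cH$ may be infinite dimensional. We assume that $H$ is self-adjoint and that $e^{-sH}$ is of trace class for all $s>0$. We first consider
\begin{equation}\label{eq:schr}
H=-\tfrac12\Delta+U(x)\qquad\text{on }L^2(\bR^N;\bC^r),
\end{equation}
defined as a sum of quadratic forms. The potential $U$ is locally integrable, bounded from below, and takes values in the Hermitian $r\times r$ matrices. It may couple all coordinates, with arbitrary strength.

\begin{theorem}\label{thm:schr}
Let $H$ be given by (\ref{eq:schr}). Let $V_a$ be multiplication by $v_a(x_a)$, where the $v_a$ are real Lipschitz functions with $|v_a|\le1$ and $|v_a'|^2\le\kappa$, and let $\sigma_{ab}=1$. Then all conclusions of Theorem \ref{thm:main} hold with $k^2J$ replaced by $\kappa/4$.
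\end{theorem}

\begin{proof}
Adding a constant, we may assume that $H\ge1$. Each $V_a$ is a bounded operator on the form domain of $H$. The map $\eta\mapsto H^{1/2}y_\eta$ is differentiable at zero in the Schatten $4$-norm, so the same is true of $y_\eta$ and of $Q_a(\eta)=H^{1/2}V_ay_\eta$. The operator in (\ref{eq:Xeta}) can be written as
\[ X_{ab}(\eta)=y_\eta V_bV_ay_\eta-\eta\;Q_b(\eta)^*\,\frac{1-e^{-\eta H}}{\eta H}\,Q_a(\eta). \]
The fraction is a contraction that converges strongly to the identity as $\eta\downarrow0$. Hence $X_{ab}$ has a right derivative at zero in Hilbert-Schmidt norm. It follows that (\ref{eq:R}) holds, with the products understood as quadratic forms, and that (\ref{eq:sum}) holds with $R$ defined as the right hand side of (\ref{eq:R}).

By the Leibniz rule we have, as quadratic forms,
\[ V_bHV_a+V_aHV_b-HV_aV_b-V_aV_bH=\nabla V_a\cdot\nabla V_b=\delta_{ab}\,v_a'(x_a)^2 . \]
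Symmetrizing (\ref{eq:R}) in $a$ and $b$, we obtain
\[ R=\frac1{N^2}\sum_a\tr\;y^2\,v_a(x_a)^2\,y^2\,v_a'(x_a)^2\le\frac\kappa N . \]
The case $a=b$ of the same identity gives $\tr\rho\,[V_a,[H,V_a]]\le\kappa$. Thus (\ref{eq:input}) holds, and the proof in Section \ref{sec:proof} applies. The first moment of $\nu$ converges absolutely because $V_a$ is bounded on the form domain. In the proof of (\ref{eq:right}) one applies (\ref{eq:bern}) to matrix elements between finite linear combinations of eigenvectors.
\end{proof}

Theorem \ref{thm:schr} applies to the quantum mechanics of several $n\times n$ matrices with a confining potential, including Yukawa couplings to fermions. Here $N$ is of order $n^2$, and we obtain $t_*\ge(\beta/2\pi)\log n^2-{\rm const}$. The Gibbs state is taken without a gauge singlet constraint. The massless supersymmetric matrix model has no Gibbs state and is not covered.

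\medskip

Our last result dispenses with (\ref{eq:signs}) and with all regularity of the observables. Its only input is a bound on the commutators.

\begin{theorem}\label{thm:LR}
Let $V_1,\dots,V_N$ be self-adjoint contractions and let $\sigma_{ab}=\sigma_{ba}$ be signs. Suppose that, for some $\alpha,\kappa\ge0$ and all $t\in\bR$,
\begin{equation}\label{eq:LR}
\frac1{N^2}\sum_{a,b}\big\|[V_b(t),V_a]_\sigma\big\|\le\alpha\,e^{\kappa|t|}.
\end{equation}
Then, for all $\beta>0$ and $t\in\bR$,
\begin{align*}
|F(t)-F(0)|&\le102\,(1+\beta\kappa)\,\alpha\;e^{2\pi|t|/\beta},\\
\frac1\beta\int\rd s\;\frac{C(s)}{\cosh(2\pi s/\beta)}&\le60\,(1+\beta\kappa)\,\alpha .
\end{align*}
\end{theorem}

\begin{proof}
We apply the sum rule after smoothing in time. Put
\[ \gamma=\lambda+2\kappa,\qquad\phi(s)=\frac{\gamma}{\pi\cosh\gamma s}. \]
Then $|\phi'|\le\gamma\phi$, $|\phi''|\le\gamma^2\phi$ and $\int\phi(s)e^{\kappa|s|}\rd s\le3$. The Fourier transform is $\widehat\phi(\omega)=1/\cosh(\pi\omega/2\gamma)$, so $\widehat\phi\ge\widehat P>0$. We write $T^\phi=\phi*T$ and $C^\phi=\phi*C$.

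The function $g(z)=\int\rd s\,\phi(s)F(z-s)$ is admissible, and $g'$ is continuous on $S$. By (\ref{eq:re}), the real part of $g$ on the upper edge is $u=T^\phi-C^\phi/2$, which is even and twice continuously differentiable. Hence (\ref{eq:normal}) applies, and its right hand side is $-\im g'(i\beta/4)$. By (\ref{eq:im}) and (\ref{eq:LR}) this is at most $3\gamma\alpha$. Using (\ref{eq:mu}) and (\ref{eq:cos}), we find
\begin{equation}\label{eq:smooth}
\int\rd\mu(\omega)\,\widehat\phi(\omega)\,\omega\tanh(\beta\omega/4)+\frac12\int\rd s\;K(s)\big(C^\phi(s)-C^\phi(0)\big)\le3\gamma\alpha .
\end{equation}

From (\ref{eq:LR}) we get $C(s)\le2\alpha e^{\kappa|s|}$ and so $C^\phi(s)\le6\alpha e^{\kappa|s|}$. For $|s|\le1/\gamma$ this gives $C^\phi(s)\le10\alpha$. Since $C^\phi$ is even and $|(C^\phi)''|\le\gamma^2C^\phi$, it also gives $|C^\phi(s)-C^\phi(0)|\le5\alpha\gamma^2s^2$. The inequality $\sinh^2x\ge\frac12x^2\cosh x$ shows that $K(s)\le s^{-2}$. Therefore
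\[ \int_{|s|\le1/\gamma}\rd s\;K(s)\,\big|C^\phi(s)-C^\phi(0)\big|\le10\gamma\alpha,\qquad C^\phi(0)\int_{|s|>1/\gamma}\rd s\;K(s)\le12\gamma\alpha . \]
Inserting these bounds into (\ref{eq:smooth}), we arrive at
\begin{equation}\label{eq:two}
\int\rd\mu(\omega)\,\widehat P(\omega)\,\omega\tanh(\beta\omega/4)+\frac12\int_{|s|>1/\gamma}\rd s\;K(s)\,C^\phi(s)\le14\gamma\alpha .
\end{equation}
Both terms on the left are non-negative.

From (\ref{eq:two}), $P\le K/\lambda$ and $\gamma\ge\lambda$ we obtain $\int PC^\phi\le28\gamma\alpha/\lambda+10\alpha\le38\gamma\alpha/\lambda$. By (\ref{eq:P}),
\[ (P*\phi)(s)\ge P(s)\int\rd s'\,e^{-\gamma|s'|}\phi(s')\ge P(s)/\pi . \]
Thus $\frac12\int PC\le60\gamma\alpha/\lambda$. As $\gamma/\lambda\le1+\beta\kappa$, this is the second claim.

For the first claim we use $F=P*T-\frac12P*C$. By (\ref{eq:elem}) and (\ref{eq:two}),
\[ |(P*T)(t)-(P*T)(0)|\le42\gamma\alpha\,\big(|t|+t^2/\beta\big)\le42\,\frac\gamma\lambda\,\alpha\,e^{\lambda|t|}. \]
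By (\ref{eq:P}), both $\frac12(P*C)(t)$ and $\frac12(P*C)(0)$ lie between $0$ and $60(\gamma/\lambda)\alpha e^{\lambda|t|}$. Adding the two estimates completes the proof.
\end{proof}

As an example, take the mean field Hamiltonian
\[ H=\sum_{a=1}^N\big(-\Delta_{x_a}+U(x_a)\big)+\frac1N\sum_{a<b}W(x_a-x_b) \]
on $L^2(\bR^{dN})$, with a bounded even interaction $W$ and a trap $U$ such that $e^{-sH}$ is of trace class for all $s>0$. Let $V_a$ be an arbitrary self-adjoint contraction acting on the $a$-th particle, and let $\sigma_{ab}=1$. Theorem 2.1 of \cite{ES} states that
\[ \|[V_b(t),V_a]\|\le\frac1N\big(e^{4\|W\|_\infty|t|}-1\big)\qquad(a\ne b). \]
Bounding the terms with $a=b$ by $2$, we obtain (\ref{eq:LR}) with $\alpha=2/N$ and $\kappa=4\|W\|_\infty$. In the Gibbs state, the interaction strength therefore enters only the prefactor:
\[ |F(t)-F(0)|\le\frac{204\,(1+4\beta\|W\|_\infty)}{N}\;e^{2\pi|t|/\beta}. \]

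\end{document}
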